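# Tensor roots of motivic local systems, and Kuga–Satake motives in every even dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a complex local system is of geometric origin as soon as one of its tensor powers is. This answers positively the geometric analogue of Serre's question on the simple connectedness of motivic Galois groups. Using the tensor structure on Nori motivic sheaves, we deduce that the existence of a motivic lift through a central torus extension is invariant under deformation. Algebraic cobordism then shows that the middle cohomology of every smooth projective variety of even dimension has a Kuga–Satake motive. We also realize motivically the variations of Hodge structure on all Shimura varieties of pre-abelian type.

## 1. Introduction

### The problem and previous results

Let $k\subset\mathbb C$ be algebraically closed, and let $G_k$ be its motivic Galois group, with coefficients extended to $\mathbb C$. Serre [Se, §8] asked whether the derived group of the reductive quotient of $G_k$ is simply connected. In lifting form, the question is whether a homomorphism $G_k\to H$ lifts through every surjection $\tilde H\to H$ whose kernel is a central torus.

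The basic case is $\mathrm{GSpin}\to\mathrm{SO}$. Let $V$ be a polarizable orthogonal Hodge structure of weight $0$. Its defining homomorphism $h$ lifts to $\tilde h:\mathbb S\to \mathrm{GSpin}(V_{\mathbb R})$, uniquely up to Tate twist. This makes the even Clifford algebra $C^+(V)$ a polarizable Hodge structure [Pa2, §1].

If $V=H^2(Y)(1)$ and $h^{2,0}(Y)=1$, then $C^+(V)$ comes from the Kuga–Satake abelian variety [KuS]. In general it has higher level. Patrikis [Pa2, §1] asked whether it is motivic whenever $V$ is, and formulated a general lifting conjecture [Pa1, §4.3].

The previous positive results concern two settings.

* **Abelian varieties.** These include the classical construction and Patrikis's extensions of it [Pa1].
* **Rigid local systems on curves.** Patrikis [Pa2, Pa3] obtained the first examples beyond abelian motives, using constructions of Katz and Yun [Yu]. Færgeman [Fa] treats the geometric origin of rigid $G$-local systems on curves in general, using announced results on ramified geometric Langlands.

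The recent preprint [OAI] concerns a different question, the algebraicity of the classical correspondence for K3 surfaces.

### Results

Motives are Nori's; the semisimple ones are André's [An], [Ar, Thm. 6.4.1].

**Theorem A.** *Let $Y$ be a smooth projective $k$-variety of dimension $2m$. Let $V$ be $H^{2m}(Y)(m)$, or the orthogonal complement in it of a nondegenerate space of algebraic classes.*

1. *The homomorphism $G_k\to \mathrm O(V_{\mathbb C})$ lands in $\mathrm{SO}(V_{\mathbb C})$ and lifts to $\mathrm{GSpin}(V_{\mathbb C})$. The lift can be chosen with coefficients in $\overline{\mathbb Q}$.*
2. *The Hodge structure $(C^+(V),\tilde h)$ is a direct summand of a finite sum of Hodge structures $H^i(Z)(j)$, with $Z$ smooth and projective over $k$.*

In particular every surface has a Kuga–Satake motive, whatever its geometric genus.

Call an irreducible complex local system on a smooth variety *geometric* if, on a dense open subset, it is a direct summand of some $R^if_*\mathbb C$ with $f$ smooth and projective. Call a local system geometric if its irreducible constituents are. The new motives come from the following theorem.

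**Theorem B.** *Let $V$ be a local system on a smooth connected complex variety $X$. If $V^{\otimes N}$ is geometric for some $N\geq1$, then $V$ is geometric.*

**Corollary C.** *The Tannaka group of semisimple geometric local systems over the geometric generic point of $X$ is an inverse limit of simply connected semisimple groups.*

For a smooth connected $k$-variety $X$, let $G_X$ be the Tannaka group, over $\mathbb C$, of Terenzi's category of motivic local systems [Te]. A homomorphism $\rho:G_X\to H$ has a fibre $\rho_x:G_k\to H$ at each $x\in X(k)$.

**Theorem D.** *Let $\rho:G_X\to H$ have reductive image. Let $\tilde H\to H$ be a surjection of linear algebraic groups whose kernel is a central torus. If one fibre $\rho_x$ lifts to $\tilde H$, then every fibre does. If moreover $X$ is a curve, then $\rho$ itself lifts after pullback along a dominant map of smooth connected curves $X'\to X$.*

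**Theorem E.** *Let $(G,\mathcal D)$ be a Shimura datum whose adjoint datum is of abelian type. Let $X=\Gamma\backslash\mathcal D^+$ with $\Gamma\subset G^{\rm der}(\mathbb Q)$ neat and arithmetic.*

1. *Every representation of $G^{\rm der}_{\mathbb C}$ defines a geometric local system on $X$.*
2. *Every polarizable $\mathbb Q$-variation of Hodge structure defined by a representation of $G$ is, on a dense open subset, a direct summand of a sum of variations $R^if_*\mathbb Q(j)$ with $f$ smooth and projective.*

This includes the half-spin variations of type $D_n^{\mathbb H}$ for $n\ge5$, which cannot be obtained from abelian schemes [De2]. Among them are Gross's Calabi–Yau variations for $\mathrm{SO}^*(4n)$, $n\geq 3$, whose geometric realization was asked for in [Gr]; see also [FL].

We do not settle Serre's question in full. Theorem A does not cover cohomology outside the middle degree, Theorem E does not cover $E_6$ or $E_7$, and we make no claim about algebraicity of cycles.

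### Method

We attach to any sheaf a *geometric singular support*, defined from all its maps to sheaves of geometric origin. For a Hecke eigensheaf with eigenvalue $V$, geometricity of $V^{\otimes N}$ forces this support to be nilpotent. Nilpotence in turn forces $V$ to be geometric.

The two microlocal steps are modelled on [AGKRRV, §14.4] and [NY], which concern ordinary singular support. The use of Hecke eigensheaves to produce motives follows [Yu, Pa3, Fa]. The one deep input to Theorem B is the unramified geometric Langlands theorem, in the form of Theorem 4.1. No ramified form of it is assumed.

## 2. Geometric singular support

Varieties are quasi-projective, and are complex in §§2–5. Let $D(X)$ be the bounded derived category of *all* sheaves of $\mathbb C$-vector spaces on $X(\mathbb C)$. Let $D_c(X)$ be its algebraically constructible part. Functors are derived.

Let $D_{\rm geo}(X)\subset D_c(X)$ be the thick subcategory generated by the $f_*\mathbb C_Y$, with $Y$ smooth and $f$ projective. We use three standard facts.

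* These categories are stable under the six operations, because they are generated by Betti realizations of constructible motives [Ay].
* A constructible complex lies in $D_{\rm geo}$ if and only if all simple constituents of its perverse cohomology do. This follows from the decomposition theorem [BBD].
* A local system lies in $D_{\rm geo}$ if and only if it is geometric. This can be checked after any dominant pullback.

### 2.1. Singular support of pro-objects

Let $X$ be smooth and $\xi\in T^*X$. The perverse sheaves $P$ with $\xi\notin SS(P)$ form a Serre subcategory. Write $\mu_\xi$ for the quotient functor.

Let $\mathbf G=(G_i)$ be a pro-object of $D_c(X)$. Perverse sheaves have finite length, so the images of the transition maps into ${}^pH^bG_i$ stabilize. Call the stable image $P_i^b$. The system $(P^b_i)_i$ has surjective transition maps and is isomorphic to ${}^pH^b\mathbf G$. Define
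$$SS(\mathbf G)=\bigcup_{b,i}SS(P_i^b)\subset T^*X.$$
Equivalently, $\xi\notin SS(\mathbf G)$ if and only if every pro-object $\mu_\xi\,{}^pH^b\mathbf G$ is zero. So $SS(\mathbf G)$ depends only on the isomorphism class of $\mathbf G$, and contains the singular support of any direct summand. It need not be closed.

Let $f:Y\to Z$ be a smooth projective map of smooth varieties, and let $\zeta\in T_z^*Z$. Put
$$Y_\zeta(\mathbf G)=\{y\in f^{-1}(z):df_y^*\zeta\in SS(\mathbf G)\}.$$
The next lemma is a form of Kashiwara's theorem on microlocally finite direct images.

**Lemma 2.1.** *Let $P$ be perverse on $Y$, with $Y_\zeta(P)$ finite. Then $\mu_\zeta\,{}^pH^af_*P=0$ for $a\ne0$. For $a=0$ this object is nonzero if and only if $Y_\zeta(P)\neq\varnothing$.*

*Proof.* Let $M\subset Y\times_ZT^*Z$ be the preimage of $SS(P)$, and let $\pi:M\to T^*Z$ be the projection. The map $\pi$ is proper. Its image is isotropic and contains $SS(f_*P)$ [KS, 5.4.4, 8.3.11]. This settles the case $Y_\zeta(P)=\varnothing$.

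In general, $\pi$ is finite over a Zariski neighbourhood of $\zeta$. Since $SS(P)$ has pure codimension $\dim Y$, every component of $M$ has dimension at least $\dim Z$. Hence $\pi(M)$ is Lagrangian near $\zeta$. Singular supports are closed and of pure dimension $\dim Z$. We may therefore replace $\zeta$ by a general point of a component of $\pi(M)$ through it.

Choose a holomorphic germ $g$ vanishing at $z$ such that the graph of $dg$ meets $\pi(M)$ transversally at $\zeta$. Let $\Phi_g$ denote the $t$-exact vanishing cycle functor.

We use the index theorem [Gi, Sa]. Suppose that $Q$ is perverse and that, near a point $y$, the graph of $dh$ meets $SS(Q)$ at most in $dh_y$. Then $(\Phi_hQ)_y$ is concentrated in degree $0$, and its dimension is the local intersection number of $dh$ with the characteristic cycle of $Q$. In particular it is nonzero exactly when $dh_y\in SS(Q)$.

This applies to $g$ and each ${}^pH^af_*P$. It also applies to $g\circ f$ and $P$: near $f^{-1}(z)$, the graph of $d(g\circ f)$ meets $SS(P)$ exactly over $Y_\zeta(P)$. Proper base change gives
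$$(\Phi_g\,{}^pH^af_*P)_z=H^a(\Phi_gf_*P)_z=\bigoplus_{y\in Y_\zeta(P)}H^a(\Phi_{g\circ f}P)_y,$$
and the lemma follows. ∎

**Lemma 2.2.** *If $Y_\zeta(\mathbf G)$ is finite, then $\zeta\in SS(f_*\mathbf G)$ if and only if $Y_\zeta(\mathbf G)\ne\varnothing$.*

*Proof.* Put $h^a=\mu_\zeta\,{}^pH^af_*$. There is a functorial spectral sequence
$$h^a({}^pH^bG_i)\Rightarrow h^{a+b}(G_i),$$
with $a$ in a bounded range independent of $i$. It therefore gives a convergent spectral sequence of pro-objects, with initial terms $(h^a(P^b_i))_i$.

Each $P_i^b$ belongs to the Serre subcategory of perverse sheaves $P$ with $Y_\zeta(P)$ finite. On this subcategory $h^a=0$ for $a\neq0$, by Lemma 2.1, and so $h^0$ is exact. Thus $h^b(\mathbf G)\cong(h^0(P_i^b))_i$, a system with surjective transition maps. It vanishes if and only if all its terms do. Now apply Lemma 2.1 again. ∎

### 2.2. Geometric completion

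For $K\in D(X)$, consider the category of arrows $K\to G$ with $G\in D_{\rm geo}(X)$. It is cofiltered. Indeed it has finite products, and if $u,v:G'\to G$ agree on $K$, then $K\to G'$ lifts to the fibre of $u-v$. We obtain a pro-object $\widehat K$ of $D_{\rm geo}(X)$, characterized by
$$\mathrm{Hom}(\widehat K,G)=\mathrm{Hom}(K,G)\qquad(G\in D_{\rm geo}(X)).$$
If a functor $F$ and its right adjoint both preserve geometric complexes, this formula gives $\widehat{FK}\cong F\widehat K$. This applies to every pullback $f^*$, to $f_*$ for proper $f$, and to tensoring with a geometric local system.

**Definition.** For $X$ smooth, $SS_{\rm geo}(K)=SS(\widehat K)$.

**Proposition 2.3.**

1. *If $p:X'\to X$ is smooth, the fibre of $SS_{\rm geo}(p^*K)$ at $x'$ is the image under $dp^*$ of the fibre of $SS_{\rm geo}(K)$ at $p(x')$.*
2. *Tensoring with a geometric local system of positive rank does not change $SS_{\rm geo}$.*
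3. *Let $f$ be smooth and projective, and suppose $Y_\zeta(\widehat K)$ is finite. Then $\zeta\in SS_{\rm geo}(f_*K)$ if and only if this set is nonempty.*

*Proof.* The functors in (1) and (2) commute with completion, are $t$-exact up to shift, and have the stated effect on ordinary singular supports. Part (3) is Lemma 2.2. ∎

**Proposition 2.4.** *Let $V$ be an irreducible local system on a smooth connected curve $U$. Let $K\ne0$ be a complex on a smooth variety $B$. If every covector in $SS_{\rm geo}(V\boxtimes K)$ has zero $T^*U$-component, then $V$ is geometric.*

*Proof.* Choose a point $b$ with $K_b\ne0$, and let $\iota:U\to U\times B$ be the slice at $b$. Let $P$ be one of the stable images attached to $\widehat{V\boxtimes K}$. By hypothesis and [KS, 5.4.5], $\iota^*P$ has locally constant cohomology.

Use the spectral sequence of Lemma 2.2 with $h^a=\mu_\xi\,{}^pH^a\iota^*$, for each nonzero $\xi\in T^*U$. It shows that
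$$\iota^*\widehat{V\boxtimes K}=\widehat{V\otimes K_b}$$
has singular support in the zero section. A shift of $\widehat V$ is a direct summand, so $SS(\widehat V)$ also lies in the zero section.

Fix $x\in U$. Let $G$ be the skyscraper sheaf at $x$ with stalk $V_x$, and let $e:V\to G$ be the restriction map. Then $G$ is geometric and perverse, and $e\neq0$. The stable image in ${}^pH^0G=G$ is a skyscraper with singular support in the zero section, so it is zero. Hence $e$ factors as $V\to G'\to G$, where $G'$ is geometric and ${}^pH^0G'\to G$ is zero.

Since $V$ lies in perverse degree $1$, the first map factors through ${}^p\tau_{\le1}G'$. The second map vanishes on ${}^p\tau_{\le0}G'$. Therefore $e$ factors through $({}^pH^1G')[-1]$. We get a nonzero map from the simple perverse sheaf $V[1]$ to the geometric perverse sheaf ${}^pH^1G'$. So $V$ is geometric. ∎

## 3. Tensor roots of Hecke eigenvalues

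Let $C_0$ be a connected projective curve with at worst nodes, and let $\omega$ be its dualizing sheaf. Let $U$ be a connected open subset of its smooth locus. The stack $\mathrm{Bun}$ of rank $r$ vector bundles on $C_0$ is smooth.

For $1\le m\le r$, let $\mathrm{Hk}_m$ classify triples $(x,E'\subset E)$, where $x\in U$ and $E/E'$ is an $m$-dimensional quotient of the fibre $E|_x$. Define
$$p(x,E'\subset E)=E',\qquad q(x,E'\subset E)=(x,E).$$
Both $q$ and $(x,p)$ are Grassmann bundles over $U\times\mathrm{Bun}$.

A *chart* is a smooth map $B\to\mathrm{Bun}$ from a variety. We write $\mathcal F_B$ for the pullback to $B$ of a complex $\mathcal F$ on the analytic stack $\mathrm{Bun}$.

Let $V$ be a rank $r$ local system on $U$. A *weak eigensheaf* for $V$ is a complex $\mathcal F$, bounded on each chart, for which there are isomorphisms
$$q_*p^*\mathcal F\cong \textstyle\bigwedge^mV\boxtimes\mathcal F\,[-m(r-m)]\qquad(1\le m\le r).\tag{3.1}$$
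We require neither constructibility nor any compatibility among these isomorphisms.

**Proposition 3.1.** *Suppose that $V$ is irreducible and has a nonzero weak eigensheaf $\mathcal F$. If $V^{\otimes N}$ is geometric, then so is $V$.*

A *Higgs field* on $E$ is an element of $H^0(C_0,\mathcal End(E)\otimes\omega)=H^1(C_0,\mathcal End(E))^\vee$. On a chart the Kodaira–Spencer map is surjective. Its dual embeds the Higgs fields on $E_b$ into $T_b^*B$.

**Lemma 3.2.** *The fibre of $SS_{\rm geo}(\mathcal F_B)$ at $b$ is a set $\Sigma(E_b)$ of Higgs fields, and it depends only on the bundle $E_b$.*

*Proof.* Take a second chart $B'$ and an isomorphism $E_b\cong E_{b'}$. This gives a point of the chart $B\times_{\mathrm{Bun}}B'$, whose tangent space surjects onto
$$T_bB\times_{H^1(\mathcal End(E_b))}T_{b'}B'.$$
So covectors at $b$ and $b'$ have the same pullback exactly when both come from the same Higgs field. Apply Proposition 2.3(1) to the two projections. ∎

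Fix $m$ and a chart $B$. Let $Y_i$ classify
$$(x,\ b,\ E_b=E_0\supset E_1\supset\dots\supset E_i),$$
where each $Q_l=E_{l-1}/E_l$ is an $m$-dimensional quotient of $E_{l-1}|_x$. All modifications take place at the same point $x$.

The map $Y_i\to Y_{i-1}$ is a base change of $q$. By induction, $(x,E_i):Y_i\to U\times\mathrm{Bun}$ is smooth, so $Y_i$ is a chart via $E_i$. Let $f:Y_N\to Y_0=U\times B$ be the projection. Base change and (3.1) give, up to shift,
$$f_*\mathcal F_{Y_N}\cong(\textstyle\bigwedge^mV)^{\otimes N}\boxtimes\mathcal F_B.\tag{3.2}$$

**Lemma 3.3.** *Let $y\in Y_N$, and view a Higgs field $\varphi$ on $E_N$ as a covector at $y$. It lies in the image of $df^*$ if and only if $\varphi$ is regular on every $E_i$. In that case it equals*
$$df^*\Big(\varepsilon\sum_{i=1}^N\mathrm{tr}(\varphi(x)\mid Q_i),\ \varphi\Big),$$
*where $\varepsilon=\pm1$ is a universal sign.*

*Proof.* Consider one step $Y_i\to Y_{i-1}$. Choose a coordinate $z$ centred at $x$ and a suitable local frame $e$ of the family $E_{i-1}$. Near the given point, $E_i$ has the frame $eg$, where
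$$g=\begin{pmatrix}(z-a)I_m&A\\0&I_{r-m}\end{pmatrix}.$$
Here $a$ is the coordinate of the moving point, $A$ is a coordinate on the Grassmannian, and the given point has $a=0$ and $A=0$.

In the frame $e$, write $\varphi=\begin{pmatrix}\alpha&\beta\\ \gamma&\delta\end{pmatrix}dz$. Regularity on $E_i$ means that $\alpha$, $\beta/z$, $z\gamma$ and $\delta$ are regular.

Represent Kodaira–Spencer classes by Čech cocycles, using a cover in which $x$ lies only in one small disc, with frame $e$. The class of a tangent vector for $E_i$ is then the cocycle for $E_{i-1}$ plus, up to a universal sign, the term $\dot gg^{-1}$ on the punctured disc. This extra term pairs with $\varphi$ as
$$\mathrm{Res}_{z=0}\mathrm{tr}(\varphi\,\dot gg^{-1})=-\dot a\,\mathrm{tr}\,\alpha(0)+\mathrm{tr}\big(\mathrm{Res}(\gamma\,dz)\,\dot A\big).$$
So $\varphi$ vanishes on the vertical tangent space exactly when $\gamma$ is regular, that is, when $\varphi$ is regular on $E_{i-1}$. In that case it is the pullback of the sum of two covectors: $\varphi$ on $Y_{i-1}$, and $\varepsilon\,\mathrm{tr}(\varphi(x)\mid Q_i)$ on $U$. Descending induction on $i$ finishes the proof. ∎

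*Proof of Proposition 3.1.*

**Step 1: every $\varphi\in\Sigma(E)$ is nilpotent over $U$.** Suppose that $\varphi(x)$ is not nilpotent, and trivialize $T_x^*U$. Choose an eigenvalue $\lambda\neq0$ of maximal absolute value. Let $m$ be its algebraic multiplicity.

Put $E_N=E$. Recursively, let $E_{i-1}\subset E_i(x)$ be the preimage of the generalized $\lambda$-eigenspace of $E_i(x)/E_i$. The field $\varphi$ is regular on all these bundles, and has the same characteristic polynomial on each. So each quotient has dimension $m$.

Choose a chart $B$ with $E_b=E_0$. Our chain is a point $y\in Y_N$. Put
$$\zeta=(\varepsilon Nm\lambda,\ \varphi)\in T_{(x,b)}^*(U\times B).$$
By Lemma 3.3, $df_y^*\zeta$ lies in $SS_{\rm geo}(\mathcal F_{Y_N})$.

We claim that $y$ is the only point over $(x,b)$ with this property. By Lemmas 3.2 and 3.3, any such point is a $\varphi$-stable chain starting at $E_0$ whose quotients $Q_i'$ satisfy
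$$\sum_i\mathrm{tr}(\varphi(x)\mid Q'_i)=Nm\lambda.$$
The left side is a sum of $Nm$ numbers of absolute value at most $|\lambda|$. Hence each of them equals $\lambda$. Since $\lambda$ has multiplicity exactly $m$, each $Q_i'$ is the quotient of the preceding fibre by the sum of its other generalized eigenspaces. This determines the chain and proves the claim.

Proposition 2.3(3) now gives $\zeta\in SS_{\rm geo}(f_*\mathcal F_{Y_N})$. On the other hand, $(\bigwedge^mV)^{\otimes N}$ is a summand of $(V^{\otimes N})^{\otimes m}$, so it is geometric. By (3.2) and Proposition 2.3(1),(2), the $T^*U$-component of $\zeta$ is zero. This contradicts $\lambda\ne0$.

**Step 2.** Choose a chart $B$ with $\mathcal F_B\ne0$. Consider the one-step correspondence $f:Y_1\to U\times B$ with $m=1$, so that $f_*\mathcal F_{Y_1}$ is a shift of $V\boxtimes\mathcal F_B$.

Suppose that $df^*\zeta$ lies in $SS_{\rm geo}(\mathcal F_{Y_1})$ at some point. By Lemma 3.3, the $T^*U$-component of $\zeta$ is, up to sign, an eigenvalue of a Higgs field in some $\Sigma(E_1)$. It is zero by Step 1.

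By Proposition 2.3(3), every covector in $SS_{\rm geo}(V\boxtimes\mathcal F_B)$ therefore has zero $T^*U$-component. Proposition 2.4 shows that $V$ is geometric. ∎

## 4. Existence of weak eigensheaves

We quote the following result. Existence is due to Frenkel–Gaitsgory–Vilonen and Gaitsgory [FGV]. The full statement is [GR, §6, in particular Thm. 6.1.3], together with the proof of the geometric Langlands conjecture in that series and the Riemann–Hilbert correspondence.

**Theorem 4.1.** *Let $V$ be an irreducible rank $r$ local system on a smooth projective complex curve of genus at least $2$. There is a perverse Hecke eigensheaf on $\mathrm{Bun}$ with eigenvalue $V$ whose singular support is the whole global nilpotent cone.*

Such a sheaf satisfies (3.1); the opposite convention for Hecke functors only replaces $V$ by its dual. Call a bundle *very stable* if it has no nonzero nilpotent Higgs field. Very stable bundles are dense, because the nilpotent cone is Lagrangian. On their locus the eigensheaf is a local system of positive rank, placed in degree $-\dim\mathrm{Bun}$.

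**Proposition 4.2.** *Let $C$ be a smooth connected projective curve, and let $U=C\smallsetminus S$ with $S$ finite and $|S|\ge3$. Let $V$ be an irreducible local system on $U$. Then $V$ has a nonzero weak eigensheaf for some nodal curve $C_0\supset U$.*

*Proof.* **The family.** Glue $C$ along $S$ to a smooth curve of genus $2$. This gives a stable curve $C_0$. Choose a projective family $\mathcal C\to T$ over a smooth pointed curve $(T,0)$, with special fibre $C_0$, smooth other fibres, and local equation $uv=t$ at each node.

Over a small disc $\Delta\subset T$, remove the sets $\{|u|=|v|\}$ near the nodes. Let $\mathcal N$ be the component of the complement that contains $U$. Then $\mathcal N\to\Delta$ is a topologically trivial fibration with fibre $U$. So $V$ extends to a local system $\mathcal V$ on $\mathcal N$.

For $t\ne0$, the complement of $\mathcal N_t$ in $C_t$ is a surface of genus $2$ with boundary. The product of the determinants of the boundary monodromies of $\mathcal V$ is $1$. Every element of $\mathrm{SL}_r(\mathbb C)$ is a commutator. Hence $\mathcal V|_{\mathcal N_t}$ extends to a local system $V_t$ on $C_t$, which is necessarily irreducible.

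**The limit sheaf.** Choose distinct nonzero $t_n\in\Delta$ tending to $0$. Let $\mathcal F_n$ be the eigensheaf of $V_{t_n}$ given by Theorem 4.1. Let $\mathcal X$ be the stack of bundles on the fibres of $\mathcal C/T$. Let
$$j:\coprod_n\mathcal X_{t_n}\to\mathcal X,\qquad i:\mathcal X_0\to\mathcal X$$
be the inclusions of analytic stacks, and set $\mathcal F=i^*j_*(\mathcal F_n)_n$.

This complex is bounded on each chart. Indeed the $\mathcal F_n$ are perverse, hence uniformly bounded, and $j_*$ has finite cohomological dimension.

Form the Hecke correspondences relative to $\Delta$, with the modification point in $\mathcal N$. The functor $j_*$ commutes with pullback along submersions, with direct images, and with tensoring by the local system $\bigwedge^m\mathcal V$. So $j_*(\mathcal F_n)_n$ satisfies the relative form of (3.1). Applying $i^*$ and proper base change for $q$ gives (3.1) for $\mathcal F$.

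**Nonvanishing.** Take an irreducible chart $\mathcal B$ of $\mathcal X$ with $\mathcal B_0\ne\varnothing$. Over $T\smallsetminus\{0\}$, the bundles that are not very stable form a constructible subset of $\mathcal B$, nowhere dense in each fibre. Its closure has dimension less than $\dim\mathcal B$ and has no component inside $\mathcal B_0$. So some $b\in\mathcal B_0$ lies outside this closure.

Near $b$, write $\mathcal B$ as the product of a ball and a disc in $T$. For large $n$, the sheaf $\mathcal F_n$ is constant on the ball, of some rank $r_n>0$, and lies in a degree independent of $n$. In that degree the stalk $\mathcal F_b$ is
$$\prod_n\mathbb C^{r_n}\Big/\bigoplus_n\mathbb C^{r_n}\neq0.\qquad∎$$

## 5. Proofs of Theorem B, Corollary C and Theorem E

*Proof of Theorem B.* Pass to a finite étale cover on which the Zariski closure of the monodromy is connected. Then replace $V$ by an irreducible constituent; the hypothesis is preserved. Now $V$ remains irreducible under every dominant pullback.

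If $X$ is a curve, shrink it and apply Propositions 4.2 and 3.1.

In general we use induction on $\dim X$. After an étale pullback, there is a smooth map $X\to S$ whose fibres are connected curves. It is defined over a countable algebraically closed field $k_0$. Choose $s\in S(\mathbb C)$ generic over $k_0$.

By the curve case, $V|_{X_s}$ is geometric. So on a dense open subset of $X_s$ it has a nonzero map to some $R^ig_*\mathbb C$, with $g$ smooth and projective. Spread $g$ out over $k_0$. We obtain:

* a smooth connected $S'$, dominant over $S$, with a $k_0$-generic point $s'$ above $s$;
* an open subset $X'\subset X\times_SS'$;
* a geometric local system $W$ on $X'$ with $\mathrm{Hom}(V|_{X'_{s'}},W|_{X'_{s'}})\ne0$.

Shrink $S'$ over $k_0$ so that $\pi:X'\to S'$ is a topological fibration. This does not remove $s'$. Then $L=R^0\pi_*(V^\vee\otimes W)$ is a nonzero local system, and $\pi^*L\subset V^\vee\otimes W$.

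Choose a smooth connected locally closed subvariety $Z_0\subset X$ that is étale over $S$ and passes through a point of $X'_{s'}\subset X_s$. By induction, $V|_{Z_0}$ is geometric. So $\pi^*L$ is geometric on
$$Z=(Z_0\times_SS')\cap X'.$$
Since $Z$ is nonempty and étale over $S'$, the local system $L$ is geometric.

Finally, the map $V\to W\otimes\pi^*L^\vee$ on $X'$ is nonzero, hence injective. Since $X'\to X$ is dominant, $V$ is geometric. ∎

Call a homomorphism $\pi_1(X)\to H(\mathbb C)$ *geometric* if every algebraic representation of $H$ yields a geometric local system.

**Corollary 5.1.** *Let $\tilde H\to H$ be an isogeny of connected reductive groups. If the composite $\pi_1(X)\to\tilde H\to H$ is geometric, then so is $\pi_1(X)\to\tilde H$.*

*Proof.* The kernel is central, say of order $N$. It acts by scalars on an irreducible representation $V$ of $\tilde H$. So $V^{\otimes N}$ is a representation of $H$, and Theorem B applies. ∎

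Geometric local systems of rank one have finite order [De1, 4.2.8]. Hence a connected reductive monodromy group of a geometric local system is semisimple.

*Proof of Corollary C.* An algebraic quotient $H$ of the Tannaka group is the monodromy group of a semisimple geometric local system on all sufficiently small étale $X'\to X$. It is connected, since finite quotients die on finite covers. So it is semisimple.

Let $\tilde H\to H$ be the simply connected cover, with finite kernel $\mu$. The obstruction to lifting $\pi_1(X')\to H$ lies in $H^2(X',\mu)$. By comparison with étale cohomology, it dies after a further étale pullback. The resulting lift is Zariski dense, and it is geometric by Corollary 5.1. So the quotient $H$ is dominated by the quotient $\tilde H$. ∎

*Proof of Theorem E.* There is a datum of Hodge type with the same connected adjoint datum. Its universal abelian scheme shows that the $G^{\rm ad}$-local system is geometric on a finite cover of $X$. Corollary 5.1 gives (1).

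For (2), let $\mathbb V$ be the given variation. By (1), on a dense open subset its local system embeds in a sum $\mathbb W$ of local systems $R^if_*\mathbb Q$. By the theorem of the fixed part, $A=\mathrm{Hom}_{\pi_1}(\mathbb V,\mathbb W)$ is a Hodge structure. The evaluation map $\mathbb V\to\mathbb W\otimes A^\vee$ is an injective morphism of variations.

Choose a CM point $x$ in the open subset. The Hodge structure $\mathbb V_x$ lies in the tensor category generated by CM abelian varieties. Since $A\subset\mathbb V_x^\vee\otimes\mathbb W_x$, the Hodge structure $A^\vee$ is a summand of a sum of terms $H^i(Z)(j)$. Conclude by the Künneth formula and semisimplicity of polarizable variations. ∎

## 6. Motivic lifts in families

We now work over $k$, and use the following facts.

1. Nori motivic sheaves have the six operations, compatibly with Betti realization. Motivic local systems on a smooth connected variety form a Tannakian category, and their realizations are geometric [IM, Te]. We place them in degree $0$.
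2. The semisimple motivic local systems are the direct sums of pure ones [IM, §6]. They are stable under pullback and include $R^if_*\mathbb Q(j)$ for $f$ smooth and projective.
3. Jacobsen's theorem [Ja] (see also [JT, Thm. 2.19]) gives an exact sequence
$$1\to\Pi_X\to G_X\to G_k\to1,\tag{6.1}$$
where $\Pi_X$ is the Zariski closure of the image of $\pi_1(X(\mathbb C))$.

### 6.1. Limit motives

We recall nearby cycles in the form due to Beilinson and Ayoub; compare [IM, §3]. Write $\mathbb L=[\mathbb Q(-1)]$.

Let $0\to\mathbb Q\to\mathcal K\to\mathbb Q(-1)\to0$ be the Kummer motivic local system on $\mathbb G_m$. Define commutative ind-algebras
$$\mathcal Log=\varinjlim_n\mathrm{Sym}^n\mathcal K,\qquad\mathcal A=\mathcal Log\otimes\varinjlim_n\,[n]_*\mathbb Q,$$
where $[n]$ is the $n$-th power map.

Let $X$ be a smooth connected curve, let $y$ be a $k$-point of its smooth completion, and let $t$ be a uniformizer at $y$. Write $i$ and $j$ for the inclusions of $y$ and of a punctured neighbourhood of it. Put
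$$\psi_yM=H^0i^*j_*(M\otimes t^*\mathcal A),$$
computed termwise on the ind-system.

The algebra structure makes $\psi_y$ a lax symmetric monoidal functor. The realization of $\mathcal A$ is the regular representation of $\widehat{\mathbb Z}\times\mathbb G_a$, and the local monodromy of $M$ is quasi-unipotent. So the colimit stabilizes, and the realization of $\psi_yM$ is a nearby stalk of $M$, compatibly with tensor products.

Realization is faithful and exact. It follows that $\psi_y$ is an exact tensor functor. It follows in the same way that $M_y\to\psi_yM$ is an isomorphism when $M$ extends over $y$. Thus $\psi_y$ defines, up to conjugacy, a section
$$s_y:G_k\to G_X$$
of (6.1).

Suppose that $M$ has unipotent monodromy at $y$. Then $\mathcal A$ can be replaced by $\mathcal Log$. The sequence $0\to\mathbb Q\to\mathcal Log\to\mathcal Log(-1)\to0$ gives
$$0\to H^0i^*j_*M\to\psi_yM\to\psi_yM(-1)\to H^1i^*j_*M\to0.$$
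So in the Grothendieck group of motives,
$$(1-\mathbb L)[\psi_yM]=[i^*j_*M].\tag{6.2}$$
For such $M$, pullback along a dominant map of curves induces an isomorphism on $i^*j_*M$, as one checks on realizations.

### 6.2. Proof of Theorem D

Any two points of $X$ lie in the image of a smooth connected curve. So we may assume that $X$ is a curve. Let $Z=\ker(\tilde H\to H)$.

**Claim.** *For some dominant $X'\to X$, the central extension $E=G_{X'}\times_H\tilde H$ of $G_{X'}$ is the pullback of a central extension $E_0$ of $G_k$ by $Z$.*

To prove the claim we may replace $X$ by dominant covers. The group $M=\rho(\Pi_X)$ is normal in a reductive group, so it is reductive. After a cover it is connected, hence semisimple. Further covers do not change it.

Let $\tilde M$ be the derived group of the preimage of $M$ in $\tilde H$. Then $\tilde M\to M$ is an isogeny, with finite kernel $\mu\subset Z$. Take $X$ affine, so that its fundamental group is free, and lift the monodromy to $\tilde M$. By Corollary 5.1 this lift is geometric.

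The families realizing it can be taken over $k$. To see this, spread them out over an open subset of $X\times S$, for a connected $k$-variety $S$. Shrink $S$ until this subset is a topological fibration over $S$, and specialize to a $k$-point of $S$.

So, after shrinking $X$, a faithful representation of $\tilde M$ gives a summand of the complexified realization of a motivic local system. The lift therefore extends to an algebraic homomorphism
$$\sigma:\Pi_X\to\tilde M$$
lifting $\rho|_{\Pi_X}$.

The group $H$ acts on $\tilde H$ by conjugation, and $\rho(G_X)$ preserves $\tilde M$. For $g\in G_X(\mathbb C)$, the homomorphisms
$$\gamma\mapsto\sigma(g\gamma g^{-1})\qquad\text{and}\qquad\gamma\mapsto{}^{\rho(g)}\sigma(\gamma)$$
have the same projection to $M$. They therefore differ by a homomorphism $\Pi_X\to\mu$.

There are only finitely many homomorphisms $\pi_1(X)\to\mu$. Choose a connected finite étale cover $X'\to X$ that kills them all. Then the graph of $\sigma|_{\Pi_{X'}}$ is a normal subgroup of $E$ and meets $Z$ trivially. By (6.1), the quotient $E_0$ is a central extension of $G_k$ by $Z$ whose pullback is $E$. This proves the claim.

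Now let $x\in X(k)$ be a point of the original curve, and let $y$ be a point above it in the completion of $X'$. Then $\rho\circ s_y$ is conjugate to $\rho_x$, and $s_y^*E\cong E_0$. So $\rho_x$ lifts if and only if $E_0$ splits. This condition does not depend on $x$, and it implies that $E$ splits. ∎

## 7. Proof of Theorem A

### 7.1. The obstruction group

Let $R$ be the maximal reductive quotient of $G_k$. It is the Tannaka group of semisimple motives. We also regard it as a Levi subgroup of $G_k$, and restrict mixed motives to it.

Call an orthogonal representation $M$ of $R$ *spin* if it lands in $\mathrm{SO}(M)$ and lifts to $\mathrm{GSpin}(M)$. Two properties are needed.

* If two of $M$, $M'$ and $M\oplus M'$ are spin, so is the third. Indeed, over $\mathrm{SO}(M)\times\mathrm{SO}(M')$, the extension $\mathrm{GSpin}(M\oplus M')$ is the Baer sum of the two Clifford extensions.
* A hyperbolic representation $P\oplus P^\vee$ is spin. The lift is given by the action of $\mathrm{GL}(P)$ on the spinor module $\bigwedge^\bullet P$.

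Let $\mathsf W$ be the $\mathbb F_2$-vector space with basis the irreducible orthogonal representations of $R$. Let $o:K_0(R)\to\mathsf W$ record their multiplicities modulo $2$. Then $o(M^\vee)=o(M)$.

Every orthogonal representation is the sum of a hyperbolic representation and of distinct irreducible orthogonal ones. So there is a subgroup $\mathsf W_0\subset\mathsf W$ such that an orthogonal $M$ is spin exactly when $o(M)\in\mathsf W_0$.

Fix $n=2m$. For a smooth projective variety $Y$, put $\chi(Y)=\sum_i(-1)^i[H^i(Y)]$. If $Y$ has pure dimension $n$, put
$$\kappa(Y)=o(H^n(Y)(m))=o(\mathbb L^{-m}\chi(Y))\in\mathsf W/\mathsf W_0.$$
The second equality holds because self-dual irreducible representations have weight $0$. We must prove that $\kappa=0$.

### 7.2. Cobordism invariance

A *double point degeneration* is a morphism $\pi:\mathcal Y\to\mathbb P^1$, with $\mathcal Y$ smooth projective of pure dimension $n+1$, whose fibre over $0$ is the sum of two smooth divisors $A$ and $B$ meeting transversally. Put $D=A\cap B$ and $\mathbb P_D=\mathbb P(\mathcal O_D\oplus N_{D/A})$.

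**Proposition 7.1.** *For every regular value $c\in\mathbb P^1(k)$,*
$$\kappa(\mathcal Y_c)=\kappa(A)+\kappa(B)-\kappa(\mathbb P_D).$$

*Proof.* We may assume $c\ne0$. Let $X$ be the open set of nonzero regular values, and put $\mathcal H^i=R^i\pi_*\mathbb Q(m)$ on $X$.

**Comparison with the limit.** Consider the pure orthogonal motivic local system
$$M=\mathcal H^n\oplus\mathcal H^n_c,$$
whose second summand is constant. Its fibre at $c$ is hyperbolic over $\mathbb C$, hence spin.

On a cover of degree at most two, $\det M$ has trivial monodromy. By (6.1) it is then a constant motive, and its value at $c$ shows that it is trivial. Theorem D gives a further dominant cover $X'$ on which $M$ lifts to $\mathrm{GSpin}$.

Choose a point $y$ above $0$ in the completion of $X'$. Restricting the lift along $s_y$ shows that $\psi_yM$ is spin. Therefore, modulo $\mathsf W_0$,
$$\kappa(\mathcal Y_c)=o(\psi_y\mathcal H^n).$$
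Poincaré duality gives $\mathcal H^{2n-i}\cong(\mathcal H^i)^\vee$. So for $i\neq n$ the contributions of degrees $i$ and $2n-i$ to $o$ cancel. Hence
$$\kappa(\mathcal Y_c)=o(\mathbb L^{-m}\Psi),\qquad\text{where }\Psi=\sum_i(-1)^i[\psi_yR^i\pi_*\mathbb Q].\tag{7.1}$$

**Computation of the limit.** The degeneration is semistable, so its monodromy is unipotent. Let $i$ now denote the inclusion of $0$ in $\mathbb P^1$. Formula (6.2), the sentence following it, and the localization triangle give
$$(1-\mathbb L)\Psi=[i^*\pi_*\mathbb Q]-[i^!\pi_*\mathbb Q].$$
Write $a=\chi(A)$, $b=\chi(B)$ and $d=\chi(D)$. The first term on the right is $a+b-d$. By Verdier duality on $\mathcal Y$, and Poincaré duality on $A$, $B$ and $D$, the second is
$$\mathbb L^{n+1}(a+b-d)^\vee=\mathbb L(a+b)-\mathbb L^2d.$$
Their difference is $(1-\mathbb L)\big(a+b-(1+\mathbb L)d\big)$. The Grothendieck group is graded by weight, so $1-\mathbb L$ is not a zero divisor. Thus
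$$\Psi=\chi(A)+\chi(B)-\chi(\mathbb P_D).$$
Substituting in (7.1) proves the proposition. ∎

### 7.3. Conclusion

Levine and Pandharipande [LP, Thm. 1] identify the algebraic cobordism group $\Omega_n(k)$ with the group generated by smooth projective $n$-folds, additively in disjoint unions, modulo the relations
$$[\mathcal Y_c]=[A]+[B]-[\mathbb P_D].$$
By Proposition 7.1, $\kappa$ factors through $\Omega_n(k)$.

By Levine and Morel [LM], $\Omega_*(k)$ is the Lazard ring. It is generated as a ring by projective spaces and Milnor hypersurfaces. The cohomology of any product of these is spanned by algebraic classes, so $R$ acts trivially on its $H^{2m}(m)$. Thus $\kappa$ vanishes on a set of generators, and $\kappa=0$.

Removing a nondegenerate space of algebraic classes removes a trivial representation, which preserves the spin property. This proves part (1) over $\mathbb C$.

A splitting of a central extension by $\mathbb G_m$ is the same as a character that restricts to the identity on $\mathbb G_m$. Our extension is defined over $\overline{\mathbb Q}$, and so are all its characters. So the lift is defined over $\overline{\mathbb Q}$.

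For part (2), let $\mathrm{MT}$ be the Tannaka group of polarizable rational Hodge structures. The homomorphism $\mathrm{MT}_{\mathbb C}\to\mathrm{SO}(V_{\mathbb C})$ has two lifts to $\mathrm{GSpin}(V_{\mathbb C})$. One is given by $\tilde h$. The other is the Hodge realization of the lift from part (1). They differ by a character $\eta$ of $\mathrm{MT}_{\mathbb C}$.

The abelianization of $\mathrm{MT}$ is the Serre group. Its representations are generated by the Hodge structures of CM abelian varieties, and these varieties are defined over $\overline{\mathbb Q}\subset k$. So $\eta$ occurs in the complexified Hodge realization of a semisimple motive over $k$.

Consequently $(C^+(V),\tilde h)\otimes\mathbb C$ is a summand of $P\otimes\mathbb C$, as a representation of $\mathrm{MT}_{\mathbb C}$, for some semisimple motive $P$ over $k$. By semisimplicity, $C^+(V)$ is a summand of the rational Hodge structure of $P$. Finally, $P$ is a summand of a finite sum of motives $H^i(Z)(j)$ with $Z$ smooth and projective over $k$. ∎
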